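# Rokhlin entropy can exceed sofic entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been an open problem whether the sofic entropy of a free ergodic action equals its Rokhlin entropy whenever it is not $-\infty$. We show that it does not. Every non-abelian free group of finite rank has a free mixing action whose sofic entropy is $\log 2$ along every sofic approximation and whose Rokhlin entropy is infinite. There are also counterexamples on finite alphabets, and counterexamples with sofic entropy zero. We deduce that Rokhlin entropy is not additive under direct products and that the subgroup formula fails. The proofs rest on a new lower bound for the entropy of generating partitions.

## 1. Introduction

Let a countable group $\Gamma$ act ergodically on a standard probability space, preserving the measure. The *Rokhlin entropy* $h^{\rm Rok}$ is the infimum of the Shannon entropies of countable generating partitions [S1]. Given a sofic approximation $\Sigma$ to $\Gamma$, the *sofic entropy* $h_\Sigma$ is the exponential growth rate of the number of finite models of the action [B3, KL]. It is $-\infty$ when there are no models. One always has $h_\Sigma\le h^{\rm Rok}$ [B3, AS].

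**Question.** For a free ergodic action with $h_\Sigma\neq-\infty$, is $h_\Sigma=h^{\rm Rok}$?

This is asked by Bowen [B5, §10], [B6, §1.7] and Seward [S2, S3], and is recorded as open by Austin, Bowen and Shriver [ABS, §1.2].

Equality was known for amenable groups, for Bernoulli shifts over sofic groups, and for Gibbs measures with strong spatial mixing, the last by work of Alpeev and of Austin and Podder; see [B5, §10]. The obstacle to a counterexample, noted in [B5] and [ABS], was that sofic entropy was the only known lower bound for Rokhlin entropy. We give a new lower bound and answer the question negatively.

**Theorem A.** Let $\Gamma$ contain a free group $F_r$, $2\le r<\infty$, with finite index. Then $\Gamma$ has a free mixing action with
$$h_\Sigma=\log 2\ \text{ for every sofic approximation }\Sigma,\qquad h^{\rm Rok}=\infty .$$
The action is by automorphisms of a compact abelian group, and is an inverse limit of Bernoulli shifts of entropy $\log2$.

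Thus Krieger's finite generator theorem, which holds for Rokhlin entropy [S1], fails for sofic entropy. A gap also occurs when a finite generator exists.

**Theorem B.** For all sufficiently large $r$, there are a subshift of finite type over $F_r$, a free mixing invariant measure on it, and $h>0$ such that
$$h_\Sigma=h\ \text{ for every }\Sigma,\qquad h+10^{-4}\le h^{\rm Rok}\le h+\log 2 .$$

The simplest examples live on $F_2=\langle a,b\rangle$. Let $L$ and $\widehat L$ be the groups of solutions of
$$3x(g)=x(ga)+x(gb)\qquad(g\in F_2)$$
with values in $\mathbb Z/2$ and in the $2$-adic integers respectively, equipped with Haar measure. So $L$ is Ledrappier's three-dot system over the free group. Put $c_0=2\cdot10^{-5}$.

**Theorem C.** The actions $L$ and $\widehat L$ are free and mixing, and
$$c_0\le h^{\rm Rok}(L)\le\log2,\qquad h^{\rm Rok}(\widehat L)=\infty .$$
We have $h_\Sigma(\widehat L)\le0$ for every $\Sigma$, and there is $\Sigma$ with $h_\Sigma(L)=h_\Sigma(\widehat L)=0$.

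Seward [S2, §1] discusses three conjectural identities for free actions:

- additivity of $h^{\rm Rok}$ under direct products;
- the identity $h^{\rm Rok}(X\times Z\mid Z)=h^{\rm Rok}(X)$;
- the subgroup formula $h^{\rm Rok}_\Lambda=[\Gamma:\Lambda]\,h^{\rm Rok}_\Gamma$.

All three fail.

**Corollary D.** There is a free ergodic action $Z$ of $F_2$ with
$$h^{\rm Rok}(Z)=h^{\rm Rok}(L\times Z)=h^{\rm Rok}(\widehat L\times Z)=0 .$$
There is a finite-index subgroup $\Lambda<F_2$ with $h_\Lambda^{\rm Rok}(L)<[F_2:\Lambda]\,h^{\rm Rok}_{F_2}(L)$.

Finally, let $\Gamma$ be the free product of $d$ cyclic groups of order $k$. The parity-check shift $X_{d,k}$ of [ABS] consists of the $x\in\mathbb F_2^\Gamma$ that sum to zero on every left coset of every free factor, with Haar measure. For $k>d\ge3$, it is proved there that along typical sofic approximations this system has completely positive entropy and $h_\Sigma=(1-d/k)\log2$.

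**Theorem E.** There is $c>0$ such that, whenever $3\le d<k\le cd^2/\log d$,
$$h^{\rm Rok}(X_{d,k})\ge(1-d/k)\log2+\frac{d}{6000k}.$$

Our method uses the tree structure of the group. We do not treat general non-amenable groups, and we do not decide whether one action can have two different finite sofic entropies.

**Method and credits.** We use Bowen's functional $F$ on partitions, in the Kikuchi form $K$ of [ABS]. Its monotonicity under splittings and its value on Markov processes are due to Bowen [B2, B4]; we reprove the versions we need.

The new step is a mountain-pass argument. A generator $\alpha$ gives a continuous path of partitions along which $K\le H(\alpha)$ and which gradually reveals the process. We stop at a moment when the process is only partly known. At that moment, spectral gap forces $K$ to exceed its limiting value by a definite amount.

The argument is analogous to sweepout bounds for Heegaard genus [La], and to the gap between iterative and optimal decoding [MMU]. Corollary D is an analogue of spatial coupling [KRU]. The contrast it uses, between expansion and long cyclic quotients, also arises in the study of rank gradient and cost.

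## 2. Preliminaries

Logarithms are natural, and $H_{\rm bin}$ is the binary entropy function. For a function $\beta$ on a $\Gamma$-space, put $\beta_g(x)=\beta(g^{-1}x)$ and $\beta_W=(\beta_g)_{g\in W}$. Then $(\beta_g)_h=\beta_{hg}$. Shifts act by $(gx)(h)=x(g^{-1}h)$.

### 2.1 Sofic entropy

Let $\Sigma=(\sigma_n:\Gamma\to{\rm Sym}(V_n))$, and write $vg=\sigma_n(g)^{-1}v$. The *empirical measure* of a labelling $x:V_n\to\mathbf A$ is the average over $v$ of the point masses at $(x(vg))_{g\in\Gamma}$. Let $\Omega_n(\mathcal O)$ be the set of labellings with empirical measure in $\mathcal O$.

Suppose $\mathbf A$ is an inverse limit of finite sets, with projections ${\rm pr}_j$, and $\mu$ is an invariant measure on $\mathbf A^\Gamma$. Then
$$h_\Sigma(\mu)=\sup_j\ \inf_{\mathcal O\ni\mu}\ \limsup_n\frac1{|V_n|}\log|{\rm pr}_j\,\Omega_n(\mathcal O)|,\tag{1}$$
where $\mathcal O$ ranges over weak\* neighbourhoods of $\mu$. This is the formula of [Au] and [B5, §7.1], for an ultrametric on $\mathbf A$.

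If $\Gamma$ is free, we may take each $\sigma_n$ to be a homomorphism, since this changes each $\sigma_n(g)$ at only $o(|V_n|)$ points.

### 2.2 Hypertrees

Let $k\ge d\ge3$. A *$(d,k)$-hypertree* on $\Gamma$ is a left-invariant family of $k$-element subsets, called hyperedges, such that each vertex $g\in\Gamma$ lies in $d$ of them and the vertex–hyperedge incidence graph is a tree. We use two examples.

- The *free hypertree* on $F_r=\langle s_1,\dots,s_r\rangle$ consists of the translates of $\{e,s_1,\dots,s_r\}$. Here $d=k=r+1$.
- On a free product of $d$ cyclic groups of order $k$, take the left cosets of the factors.

Let $E_1,\dots,E_d$ be the hyperedges through $e$. Their union $S$ is a symmetric generating set; let $B_n$ be its word balls. A *subtree* is a single vertex or a finite connected union of hyperedges.

For any left-invariant function $m(E,v)$ of incident pairs,
$$\sum_i\sum_{v\in E_i}m(E_i,v)=k\sum_jm(E_j,e).\tag{2}$$
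Indeed, the pairs on the left that are translates of $(E_j,e)$ correspond to the $k$ elements $v$ with $e\in vE_j$.

Say that an action has *finite range* if the mean-zero functions $\varphi$ with $\langle\varphi,\varphi_g\rangle=0$ for all but finitely many $g$ are dense in $L^2_0$. Such an action is mixing. Bernoulli shifts have finite range, and the property passes to inverse limits and to subgroups. We also note that a mixing action of a torsion-free group on a non-atomic space is free.

**Lemma 2.1.** Suppose the action has finite range. For real $\varphi\in L^2$, put $\bar\varphi_E=k^{-1}\sum_{v\in E}\varphi_v$. Then
$$\frac1d\sum_i{\rm Var}(\bar\varphi_{E_i})\le\lambda\,{\rm Var}(\varphi),\qquad\lambda=\frac{(\sqrt{d-1}+\sqrt{k-1})^2}{dk}.$$
Here $\lambda\le4/d$, and $\lambda\le8/9$ if $d=k$.

*Proof.* Assume $\mathbb E\varphi=0$. By (2), the left side equals $\langle\varphi,M\varphi\rangle$, where $M=(dk)^{-1}\sum_i\sum_{v\in E_i}v$ is a self-adjoint element of the group ring.

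In the right regular representation, $M=N^*N/(dk)$, where $N$ is the incidence operator of the biregular tree. It is standard that $\|N\|=\sqrt{d-1}+\sqrt{k-1}$. Hence every coefficient of $M^{2n}$ is at most $\lambda^{2n}$. For $\varphi$ in the dense set above, this gives $\langle\varphi,M^{2n}\varphi\rangle\le C_\varphi\lambda^{2n}$. So the spectral measure of $\varphi$ is supported in $[-\lambda,\lambda]$, and the lemma follows by density. ∎

### 2.3 Check processes

Let $A$ be a finite set with $|A|\ge2$, and let $G$ be a finite abelian group. For each incident pair, fix a map $\pi_{E,v}:A\to G$ whose fibres all have size $|A|/|G|$, with $\pi_{gE,gv}=\pi_{E,v}$. Consider the equations
$$\sum_{v\in E}\pi_{E,v}(\xi_v)=y_E.\tag{3}$$

If a hyperedge is attached to a subtree, each solution on the subtree has exactly $|A|^{k-1}/|G|$ extensions. So, for any right-hand sides, the uniform measures on solutions over subtrees are consistent. They define a measure $\mu_y$ on $A^\Gamma$. If $A$ is a group and the $\pi_{E,v}$ are homomorphisms, then $\mu_y$ is Haar measure on the coset of solutions.

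Let $\mathcal Y$ be an invariant $\sigma$-algebra. An $A$-valued function $\xi$ is a *check process over $\mathcal Y$* if the conditional law of $\xi_\Gamma$ given $\mathcal Y$ is $\mu_y$ for some $\mathcal Y$-measurable $(y_E)$. It is *bijective* if all the $\pi_{E,v}$ are bijections. Put
$$f=\log|A|-\tfrac dk\log|G|.$$

The invariant measure $\mu_0$ has finite range, as does its product with a Bernoulli shift. To see this, note that two disjoint subtrees lie in the branches attached to distinct vertices $u,v$ of some hyperedge. Since $k\ge3$, the values $\xi_u,\xi_v$ are independent, and the two branches are generated independently from them. So the restrictions of $\xi$ to the two subtrees are independent.

## 3. A path of partitions

Fix a hypertree and an invariant $\sigma$-algebra $\mathcal Y$. A *variable* is a countably valued function of finite Shannon entropy. **In Sections 3 and 4, all entropies are conditional on $\mathcal Y$.** Define
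$$K(\beta)=(1-d)H(\beta)+\frac1k\sum_{i=1}^dH(\beta_{E_i}).$$
We write $K(\beta,\gamma)$ for the value of $K$ on the pair $(\beta,\gamma)$.

**Lemma 3.1.**

(a) We have $-(d-1)H(\gamma\mid\beta)\le K(\beta,\gamma)-K(\beta)\le H(\gamma\mid\beta)$. In particular $K(\beta)\le H(\beta)$, and $K$ is continuous for the Rokhlin distance $H(\beta\mid\gamma)+H(\gamma\mid\beta)$.

(b) If $\gamma$ is determined by $\beta_s$ and $\mathcal Y$ for some $s\in S$, then $K(\beta,\gamma)\le K(\beta)$.

*Proof.* Put $\delta=H(\gamma\mid\beta)$. Then
$$K(\beta,\gamma)-K(\beta)=(1-d)\delta+\frac1k\sum_iH(\gamma_{E_i}\mid\beta_{E_i}).\tag{4}$$
The sum is nonnegative and is at most $\sum_i\sum_{v\in E_i}H(\gamma_v\mid\beta_{E_i})$. Each of these $dk$ terms is at most $\delta$, which proves (a).

For (b), choose $j$ with $s\in E_j$. The term indexed by $(E_i,v)$ vanishes when $E_i=vE_j$, because then $vs\in E_i$. There are $k$ such pairs, so the sum is at most $(d-1)k\delta$. ∎

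Enumerate $\Gamma$ as $g_0=e,g_1,g_2,\dots$ in order of nondecreasing word length. For $j\ge1$ we have $g_j=sg_i$ for some $s\in S$ and $i<j$. Thus Lemma 3.1(b) shows that, for any variables $\beta,\alpha$,
$$K(\beta,\alpha_{g_0},\dots,\alpha_{g_j})\ \text{ is nonincreasing in }j\ge0.\tag{5}$$

**Lemma 3.2.** If $\xi$ is a check process over $\mathcal Y$, and the variable $\beta$ is determined by $\xi_\Gamma$ and $\mathcal Y$, then $K(\beta,\xi)\ge f$.

*Proof.* By (5) and Lemma 3.1(a),
$$K(\beta,\xi)\ge K(\beta,\xi_{B_n})\ge K(\xi_{B_n})-(d-1)H(\beta\mid\xi_{B_n}).$$
The last term tends to zero, so it suffices to show that $K(\xi_{B_n})=f$.

A subtree $W$ has $(|W|-1)/(k-1)$ hyperedges. With $\kappa=\log|G|/(k-1)$, it follows that
$$H(\xi_W)=(\log|A|-\kappa)|W|+\kappa.$$
Let $t$ be the number of vertices of $B_n\setminus\{e\}$ in one branch at $e$. Then $|B_n|=1+dt$ and $|E_iB_n|=k(1+(d-1)t)$. Hence
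$$(1-d)|B_n|+\frac1k\sum_i|E_iB_n|=1,$$
and $K(\xi_{B_n})=\log|A|-\kappa+(1-d+d/k)\kappa=f$. ∎

Let
$${\rm err}(\xi\mid\beta)=\mathbb E\big[1-\max_x\mathbb P(\xi=x\mid\beta,\mathcal Y)\big].$$
This is the least probability of error in guessing $\xi$ from $\beta$ and $\mathcal Y$.

**Lemma 3.3.** Suppose $\mathcal Y$ is non-atomic. Let $\xi$ be a check process over $\mathcal Y$, and let $\alpha$ be a variable such that $\alpha_\Gamma$ and $\mathcal Y$ determine $\xi$. For every $0<\eta\le1/2$ there is a variable $\beta$ with
$${\rm err}(\xi\mid\beta)=\eta,\qquad K(\beta)\le H(\alpha).$$

*Proof.* Choose a $\mathcal Y$-measurable function $U$, uniformly distributed on $[0,1]$. For $t=j+\theta$ with $j\ge0$ an integer and $\theta\in[0,1]$, let $\beta^t$ record $\alpha_{g_0},\dots,\alpha_{g_{j-1}}$, and also record $\alpha_{g_j}$ on the event $\{U<\theta\}$.

For $t\le1$ we have $K(\beta^t)\le H(\beta^t)\le H(\alpha)$. For $t\ge1$, Lemma 3.1(b) and (5) give $K(\beta^t)\le K(\alpha)\le H(\alpha)$.

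For $t,t'\in[j,j+1]$, a guess based on $\beta^t$ can be reproduced from $\beta^{t'}$ outside an event of probability $|t-t'|$. So ${\rm err}(\xi\mid\beta^t)$ is continuous in $t$. It starts at $1-1/|A|\ge1/2$ and tends to zero by martingale convergence. It therefore takes the value $\eta$. ∎

## 4. Two barriers

In this section the action has finite range, $\xi$ is a check process over $\mathcal Y$, and $\beta$ is any variable. Let $p_v$ be the conditional law of $\xi_v$ given $\beta_v$ and $\mathcal Y$. Put
$$\varepsilon_v=1-\max_xp_v(x),\qquad\eta=\mathbb E\varepsilon_e={\rm err}(\xi\mid\beta),\qquad h=H(\xi\mid\beta).$$
Since $\mathcal Y$ is invariant, $\varepsilon_v$ is the translate of $\varepsilon_e$ by $v$.

Given a hyperedge $E$ and $I\subseteq E$, let $P_I$ be the conditional law of $\xi_I$ given $\beta_E$ and $\mathcal Y$. Since $\mathbb E[-\log p_v(\xi_v)]=h$, the Kullback–Leibler divergence satisfies
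$$\mathbb E\,{\rm KL}\Big(P_I\,\Big\|\bigotimes_{v\in I}p_v\Big)=|I|h-H(\xi_I\mid\beta_E).\tag{6}$$

The first barrier does not depend on the alphabet. This uniformity is what will produce infinite Rokhlin entropy.

**Lemma 4.1.** Suppose the hypertree is the free hypertree and $\xi$ is bijective. Then $K(\beta,\xi)\le K(\beta)$. If $\eta=1/4$, then
$$K(\beta,\xi)\le K(\beta)-c_0 .$$

*Proof.* All hyperedges are translates of a single hyperedge $E$, and $d=k$. By (4),
$$D:=K(\beta)-K(\beta,\xi)=(k-1)h-H(\xi_E\mid\beta_E).$$
Given $\mathcal Y$, any $k-1$ coordinates of $\xi_E$ determine the last. So for every $w\in E$, the quantity (6) with $I=E\setminus\{w\}$ equals $D$. In particular $D\ge0$.

Put $\tau=\sqrt{D/2}$. By the inequalities of Pinsker and Jensen,
$$\mathbb E\,d_{\rm TV}\Big(P_{E\setminus\{w\}},\bigotimes_{v\ne w}p_v\Big)\le\tau\qquad(w\in E).\tag{7}$$

Sample the coordinates $v\ne w$ independently from the $p_v$, and solve (3) for the coordinate at $w$. Let $q_w$ be the resulting law. By (7), $\mathbb E\,d_{\rm TV}(P_{\{w\}},q_w)\le\tau$. Applying (7) with a different omitted vertex gives $\mathbb E\,d_{\rm TV}(P_{\{w\}},p_w)\le\tau$. Hence $\Delta_w=d_{\rm TV}(p_w,q_w)$ satisfies $\mathbb E\Delta_w\le2\tau$.

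Let $u,v,w\in E$ be distinct. Condition on the sampled coordinates other than $u$ and $v$. The probability of any given value at $w$ is then $\sum_xp_u(x)p_v(\psi x)$ for some permutation $\psi$ of $A$. This is at most $1-\varepsilon_u$. By the rearrangement inequality, it is also at most $(1-\varepsilon_u)(1-\varepsilon_v)+\varepsilon_u\varepsilon_v$. Therefore
$$\varepsilon_w\ge\varepsilon_u-\Delta_w,\qquad\varepsilon_w\ge\varepsilon_u+\varepsilon_v-2\varepsilon_u\varepsilon_v-\Delta_w.\tag{8}$$

The first inequality, used in both directions, gives $\mathbb E(\varepsilon_u-\varepsilon_w)^2\le\mathbb E|\varepsilon_u-\varepsilon_w|\le4\tau$. By Lemma 2.1,
$$\tfrac19{\rm Var}(\varepsilon_e)\le{\rm Var}(\varepsilon_e)-{\rm Var}(\bar\varepsilon_E)=\frac1{2k^2}\sum_{u,w\in E}\mathbb E(\varepsilon_u-\varepsilon_w)^2\le2\tau.$$
Thus $\mathbb E[\varepsilon_u\varepsilon_v]\le\mathbb E\varepsilon_e^2\le\eta^2+18\tau$. Taking expectations in the second inequality of (8) yields
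$$\eta-2\eta^2\le38\tau.$$
For $\eta=1/4$ this gives $\tau\ge1/304$, so $D=2\tau^2>c_0$. ∎

The second barrier applies to processes with $f>0$. Call a check process *separating* if $G=\mathbb F_2$ and any two elements of $A$ are distinguished by at least $d/4$ of the maps $\pi_{E_i,e}$. For $d\ge8$, put
$$c_1=\frac d{3000k}-H_{\rm bin}(4/d)-\frac4d\log|A|.$$

**Lemma 4.2.** If $d\ge8$, $\xi$ is separating and $\eta=4/d$, then $K(\beta,\xi)\le K(\beta)-c_1$.

*Proof.* Put $D_i=kh-H(\xi_{E_i}\mid\beta_{E_i})$. By (4),
$$K(\beta)-K(\beta,\xi)=\frac1k\sum_iD_i-h.$$
Fano's inequality gives $h\le H_{\rm bin}(\eta)+\eta\log|A|$. It remains to show that $d^{-1}\sum_iD_i\ge1/3000$.

Let $\delta_{E,v}$ be the probability that $\pi_{E,v}$ distinguishes two independent samples from $p_v$. The samples differ with probability between $\varepsilon_v$ and $2\varepsilon_v$. Hence
$$\delta_{E,v}\le2\varepsilon_v,\qquad\sum_{E\ni v}\delta_{E,v}\ge\tfrac d4\,\varepsilon_v.\tag{9}$$

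Put $\Theta_i=\sum_{v\in E_i}\delta_{E_i,v}$. Under $p_v$, the mean of $(-1)^{\pi_{E,v}}$ has absolute value $\sqrt{1-2\delta_{E,v}}\le\exp(-\delta_{E,v})$. So the product law $\bigotimes_{v\in E_i}p_v$ violates the equation at $E_i$ with probability at least $(1-\exp(-\Theta_i))/2$. The law $P_{E_i}$ never violates it.

If a law $P$ is supported on a set $C$, then ${\rm KL}(P\|Q)\ge-\log Q(C)\ge1-Q(C)$. By (6), therefore,
$$D_i\ge\tfrac12\,\mathbb E[1-\exp(-\Theta_i)].$$

Let $\Theta=\Theta_i$ for an independent uniform index $i$. By (2) and (9), $\mathbb E\Theta\ge k\eta/4\ge1$. By (9), Lemma 2.1 and $\lambda\le\eta$,
$$\mathbb E\Theta^2\le4k^2(\eta^2+\lambda\eta)\le8k^2\eta^2.$$
The Paley–Zygmund inequality gives
$$\mathbb P(\Theta\ge1/2)\ge\frac{(\mathbb E\Theta)^2}{4\,\mathbb E\Theta^2}\ge\frac1{512}.$$
Hence $d^{-1}\sum_iD_i\ge(1-\exp(-1/2))/1024>1/3000$. ∎

## 5. Lower bounds for Rokhlin entropy

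**Proposition 5.1.** Consider the measure $\mu_0$ defined by (3) with all $y_E=0$.

(a) For a bijective process on the free hypertree, $h^{\rm Rok}(\mu_0)\ge c_0$.

(b) For a separating process with $d\ge8$, $h^{\rm Rok}(\mu_0)\ge f+c_1$.

*Proof.* Let $\alpha$ be a generator of finite entropy. Take the product with a nontrivial Bernoulli shift, and let $\mathcal Y$ be the $\sigma$-algebra of that shift. The product has finite range, and the coordinate $\xi$ at $e$ is a check process over $\mathcal Y$.

Apply Lemma 3.3 with $\eta=1/4$ in case (a) and $\eta=4/d$ in case (b). Let $c$ be $c_0$ or $c_1$ accordingly. The barrier lemmas and Lemma 3.2 give
$$H(\alpha)\ge K(\beta)\ge K(\beta,\xi)+c\ge f+c.$$
In case (a), $f=0$. ∎

*Proof of Theorem E.* Take $A=G=\mathbb F_2$, with every $\pi_{E,v}$ the identity. This process is separating, and $f=(1-d/k)\log2$. If $d<k\le cd^2/\log d$ with $c$ sufficiently small, then $d\ge8$ and $c_1\ge d/(6000k)$. Apply Proposition 5.1(b). ∎

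**Proposition 5.2.** Let $F_r$ act with finite range. Let $\mathcal Y_1\subseteq\mathcal Y_2\subseteq\cdots$ be non-atomic invariant $\sigma$-algebras that together generate all measurable sets. Suppose that for all $n<m$, the algebra $\mathcal Y_m$ is generated by $\mathcal Y_n$ and the translates of a bijective check process $\xi^{n,m}$ over $\mathcal Y_n$ on the free hypertree. Then $h^{\rm Rok}=\infty$.

*Proof.* Fix $n$, and define $K$ relative to $\mathcal Y=\mathcal Y_n$. If a variable $\gamma$ is $\mathcal Y_m$-measurable, then Lemmas 4.1 and 3.2 give
$$K(\gamma)\ge K(\gamma,\xi^{n,m})\ge0.$$
As $m$ varies, such variables are dense in the Rokhlin distance. So $K\ge0$ on all variables.

Suppose $\alpha$ is a generator of finite entropy. Apply Lemma 3.3 to $\xi^{n,n+1}$ with $\eta=1/4$. By Lemma 4.1,
$$H(\alpha\mid\mathcal Y_n)\ge K(\beta)\ge K(\beta,\xi^{n,n+1})+c_0\ge c_0.$$
This holds for every $n$. But $H(\alpha)<\infty$ implies $H(\alpha\mid\mathcal Y_n)\to0$, a contradiction. ∎

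## 6. Proof of Theorem A

Let $\Lambda=\langle s_1,\dots,s_r\rangle$ be the given free subgroup of $\Gamma$. Define an equivariant linear map on $\mathbb F_2^\Gamma$ by
$$(Tx)(g)=\sum_{i=1}^rx(gs_i).$$
Choose distinct irreducible polynomials $Q_1,Q_2,\dots\in\mathbb F_2[t]$, none equal to $t$. Our system is the compact group
$$X=\{(x^0,x^1,\dots):\ x^n\in\mathbb F_2^\Gamma,\quad x^{n-1}=Q_n(T)x^n\text{ for }n\ge1\},$$
with Haar measure.

**Structure.** Let $Q=t^D+\sum_{j<D}q_jt^j$ with $D\ge1$ and $q_0=1$. Its companion map
$$C(z_0,\dots,z_{D-1})=\Big(z_1,\dots,z_{D-1},\sum_{j<D}q_jz_j\Big)$$
is invertible. The substitution $\xi_g=((T^jx)(g))_{0\le j<D}$ is an affine bijection from the solutions of $Q(T)x=y$ to the solutions of
$$C\xi_g+\sum_{i=1}^r\xi_{gs_i}=(0,\dots,0,y(g))\qquad(g\in\Gamma).\tag{10}$$

These equations decouple over the left cosets of $\Lambda$. On each coset they form a bijective system (3) on the free hypertree, so they are always solvable. Thus $Q(T)$ is surjective and preserves Haar measure. Consequently $X$ is an inverse limit of copies of the Bernoulli shift $\mathbb F_2^\Gamma$. In particular it is free, has finite range, and is mixing.

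**Rokhlin entropy.** Restrict the action to $\Lambda$. Let $\mathcal Y_n$ be generated by $x^n$ together with all $x^m(g)$, $m\ge0$, $g\notin\Lambda$. Distinct left cosets are independent.

For $n<m$, apply (10) with $Q=Q_{n+1}\cdots Q_m$, $x=x^m$ and $y=x^n$. Given $\mathcal Y_n$, the process $\xi_\Lambda$ has Haar measure on its coset of solutions, and it generates $\mathcal Y_m$ over $\mathcal Y_n$. By Proposition 5.2, the $\Lambda$-action has no generator of finite entropy.

If $\alpha$ were such a generator for $\Gamma$, and $\Gamma=\Lambda R$ with $R$ finite, then $\alpha_R$ would be one for $\Lambda$. Hence $h^{\rm Rok}(X)=\infty$.

**Sofic entropy.** Fix $\Sigma$. We use (1), with ${\rm pr}_j$ the projection to levels $0,\dots,j$. Define $T_n$ on $\mathbb F_2^{V_n}$ by $(T_nx)(v)=\sum_ix(vs_i)$.

For the upper bound, fix $j$ and $0<\delta<1/2$. If $\mathcal O$ is small and $n$ is large, each member of $\Omega_n(\mathcal O)$ satisfies $x^{i-1}=Q_i(T_n)x^i$, for $1\le i\le j$, outside $\delta|V_n|$ sites. Its projection is determined by $x^j$ and the $j$ sets where these equations fail. So there are at most
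$$2^{|V_n|}\exp\big(jH_{\rm bin}(\delta)|V_n|\big)$$
projections. Letting $\delta\to0$ gives $h_\Sigma\le\log2$.

For the lower bound, pass to a subsequence along which all the limits
$$\theta_i=\lim_n\frac{\dim\ker Q_i(T_n)}{|V_n|}$$
exist. The $Q_i$ are pairwise coprime, so the sum of their kernels is direct. Therefore $\sum_i\theta_i\le1$.

Fix $j$ and $\mathcal O$. After shrinking $\mathcal O$, we may assume that it constrains only levels $0,\dots,m$ for some $m>j$. Choose $x^m\in\mathbb F_2^{V_n}$ uniformly, define the lower levels by $x^{i-1}=Q_i(T_n)x^i$, and set the higher levels to zero. The empirical measure of $x^m$ converges in probability to the Bernoulli measure, and the lower levels are given by local rules. So for large $n$, at least half the choices of $x^m$ give members of $\Omega_n(\mathcal O)$.

The map $x^m\mapsto x^j$ is linear, with kernel of dimension $\sum_{j<i\le m}\dim\ker Q_i(T_n)$. Hence
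$$\limsup_n\frac1{|V_n|}\log|{\rm pr}_j\Omega_n(\mathcal O)|\ge\Big(1-\sum_{i>j}\theta_i\Big)\log2.$$
The right side does not depend on $\mathcal O$ and tends to $\log2$ as $j\to\infty$. ∎

## 7. Proofs of Theorem C and Corollary D

**Rokhlin entropy.** Let $L_m$ be the solution group with values in $\mathbb Z/2^m$, so $L=L_1$. All coefficients in the defining equation are units, so $L_m$ is a bijective check process on the free hypertree. Proposition 5.1(a) gives $h^{\rm Rok}(L)\ge c_0$. The coordinate partition gives $h^{\rm Rok}(L)\le\log2$.

For $n<m$, write an element of $L_m$ as $\bar x+2^n\xi$, where $\bar x(g)\in\{0,\dots,2^n-1\}$ and $\xi_g\in\mathbb Z/2^{m-n}$. Given $\bar x\in L_n$, the equations become
$$3\xi_g-\xi_{ga}-\xi_{gb}=-2^{-n}\big(3\bar x(g)-\bar x(ga)-\bar x(gb)\big),$$
where the right side is computed in $\mathbb Z$ and then reduced. Thus $L_m\to L_n$ is onto, and $\xi$ is a bijective check process over $L_n$.

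It follows that $\widehat L=\varprojlim L_m$ has finite range. Both $L$ and $\widehat L$ are therefore mixing and free. Proposition 5.2 gives $h^{\rm Rok}(\widehat L)=\infty$.

**The bound $h_\Sigma(\widehat L)\le0$.** Let $V$ be a finite $F_2$-set. The integer matrix given by $(Mx)(v)=3x(v)-x(va)-x(vb)$ has all its singular values in $[1,5]$. So $0<|\det M|\le5^{|V|}$.

Fix $j<m$. At most $|V|\log_25/(m-j)$ diagonal entries in the Smith normal form of $M$ have $2$-adic valuation greater than $m-j$. Only these entries contribute to the reduction modulo $2^j$ of $\ker(M\bmod2^m)$. That reduction therefore has at most $5^{j|V|/(m-j)}$ elements.

Given $0<\delta<1/2$, choose $\mathcal O$ so that $Mx\bmod2^m$ is supported on at most $\delta|V|$ sites for every labelling $x$ with empirical measure in $\mathcal O$. For each possible value of $Mx\bmod 2^m$, the solutions form a coset of the kernel. So the $j$-th term of (1) is at most
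$$H_{\rm bin}(\delta)+\delta m\log2+\frac{j\log5}{m-j}.$$
Let $\delta\to0$ and then $m\to\infty$.

**An approximation with entropy zero.** Let $\ell:F_2\to\mathbb Z$ send $a$ and $b$ to $1$. Choose decreasing finite-index normal subgroups $\Gamma_n$ with trivial intersection and $\ell(\Gamma_n)\subseteq2^n\mathbb Z$.

For a free group of finite rank, finitely supported invariant measures are weak\* dense among the invariant measures of any finite-alphabet full shift [B1]. The same follows for profinite alphabets by approximating with finite quotients. Taking rational weights, we obtain labelled finite $F_2$-sets $U_n$ whose empirical measures converge to Haar measure on $\widehat L$.

The sets $V_n=U_n\times F_2/\Gamma_n$ form a sofic approximation $\Sigma$. Pulling back the labellings does not change their empirical measures. Hence $h_\Sigma(\widehat L)\ge0$ and, by reduction modulo $2$, $h_\Sigma(L)\ge0$.

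On $V_n$, the function $\ell$ is defined modulo $2^n$. A binary labelling is determined by its values on the level $\ell=0$ and the set of sites where the three-dot equation fails. That level has density $2^{-n}$. So $h_\Sigma(L)\le H_{\rm bin}(\delta)$ for every small $\delta>0$. This completes the proof of Theorem C. ∎

*Proof of Corollary D.* Let $Z=\varprojlim F_2/\Gamma_n$, with Haar measure and the translation action. This action is free and ergodic. Let $\zeta^n$ be the indicator of the identity coset in $F_2/\Gamma_n$. It generates that finite factor, and $H(\zeta^n)\to0$.

On $\widehat L\times Z$, let $\omega^{j,n}(x,z)$ equal $x(e)\bmod2^j$ if $\ell(z)\equiv0\pmod{2^n}$, and a dummy symbol otherwise. For fixed $j$, we have $H(\omega^{j,n})\to0$ as $n\to\infty$. Its translates record $x(g)\bmod2^j$ whenever $\ell(g)\equiv\ell(z)\pmod{2^n}$. By iterating
$$x(g)=3^{-1}\big(x(ga)+x(gb)\big),$$
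they determine all of $x\bmod2^j$.

For a rapidly increasing sequence $n_j$, the join of all the $\zeta^{n_j}$ and $\omega^{j,n_j}$ has arbitrarily small entropy, so it is essentially countable. It generates $\widehat L\times Z$. The same argument applies to $L\times Z$ and to $Z$.

Finally, let $\Lambda=\ell^{-1}(N\mathbb Z)$, which has index $N$. The same recursion shows that $x(e)$ generates $L$ under $\Lambda$. For $N=40000$, therefore,
$$h_\Lambda^{\rm Rok}(L)\le\log2<Nc_0\le N\,h_{F_2}^{\rm Rok}(L).\qquad∎$$

## 8. Proof of Theorem B

We use nonlinear checks, chosen so that their solutions can be counted on every sofic approximation. Put $k=d=r+1$, $s_0=e$, $E=\{s_0,\dots,s_r\}$ and $\rho=1/(24k^4)$.

### 8.1 The system

For large $k$ there is a set $A\subseteq\mathbb F_2^k$ of size $2k^{10}$ such that:

1. $A$ is closed under adding the all-ones vector;
2. distinct elements of $A$ differ in at least $k/4$ coordinates;
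3. $\widehat A(z):=|A|^{-1}\sum_{x\in A}(-1)^{z\cdot x}$ satisfies $|\widehat A(z)|\le\rho$ for every $z\ne0$.

Indeed, take $k^{10}$ independent uniform vectors and their complements. By Hoeffding's inequality, (2) or (3) fails with probability at most
$$2k^{20}\exp(-k/8)+2^{k+1}\exp(-k^{10}\rho^2/2),$$
which tends to zero. Property (1) implies that $\widehat A(z)=0$ whenever $z$ has weight one.

Index the coordinates by $0,\dots,r$, and consider the subshift of $A^{F_r}$ defined by
$$\sum_{i=0}^rx(gs_i)_i=0\qquad(g\in F_r).$$
Give it the measure $\mu_0$ of Section 2.3. This is a free mixing separating check process, with $f=\log(|A|/2)>0$. As $k\to\infty$ we have $c_1\to1/3000$. So for large $k$, Proposition 5.1(b) gives
$$f+10^{-4}\le h^{\rm Rok}\le\log|A|=f+\log2.$$

It remains to prove that $h_\Sigma=f$ for every $\Sigma$. We use Dobrushin's inductive form of the cluster expansion [D].

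### 8.2 Counting solutions

Let $V=V_n$, and let $x$ be uniform on $A^V$. Each $c\in V$ indexes a *check*, which involves the sites $cE$. It is satisfied when
$$\chi_c(x)=(-1)^{\sum_ix(cs_i)_i}$$
equals $1$. For a set $J$ of checks, put $\chi_J=\prod_{c\in J}\chi_c$. Then
$$\mathbb E\chi_J=\prod_{v\in V}\widehat A(z_v),\qquad z_v=\big(1_J(vs_i^{-1})\big)_{i=0}^r.$$
Since $z_v\ne0$ for $v\in J$, we have $|\mathbb E\chi_J|\le\rho^{|J|}$.

Call two checks adjacent if they share a site, and let $J^+$ consist of $J$ and its neighbours. Then $|J^+|\le k^2|J|$. By the standard bound for graphs of degree at most $k^2$, each check lies in at most $(3k^2)^j$ connected sets of size $j$.

For a set $\mathcal C$ of checks, put
$$\Xi(\mathcal C)=\mathbb E\prod_{c\in\mathcal C}(1+\chi_c)=2^{|\mathcal C|}\,\mathbb P(\text{all checks in }\mathcal C\text{ hold}).$$
We claim that $\Xi(\mathcal C)>0$ and
$$\Big|\frac{\Xi(\mathcal C)}{\Xi(\mathcal C\setminus\{c\})}-1\Big|\le k^{-2}\qquad(c\in\mathcal C).\tag{11}$$

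To prove this, expand the product and group the terms by the connected component containing $c$:
$$\Xi(\mathcal C)-\Xi(\mathcal C\setminus\{c\})=\sum_{\substack{c\in J\subseteq\mathcal C\\J\text{ connected}}}\mathbb E[\chi_J]\,\Xi(\mathcal C\setminus J^+).\tag{12}$$
By induction on $|\mathcal C|$,
$$\frac{\Xi(\mathcal C\setminus J^+)}{\Xi(\mathcal C\setminus\{c\})}\le(1-k^{-2})^{-k^2|J|}\le4^{|J|}.$$
After division by $\Xi(\mathcal C\setminus\{c\})$, the terms of (12) with $|J|=j$ therefore contribute at most $(12k^2\rho)^j=(2k^2)^{-j}$ in absolute value. Summing over $j\ge1$ proves (11) and positivity.

Next we use the tree structure. Fix a ball $W=B_R$ and an integer $m$. Call $u\in V$ *good* if $g\mapsto ug$ is injective on $B_{R+2m+2}$. All but $o(|V|)$ points are good. We need the following fact.

$(*)$ *Every nonempty finite family of hyperedges, none contained in $W$, has a vertex outside $W$ that lies in exactly one member of the family.*

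To prove it, take an outer vertex of a member farthest from $e$.

Apply $(*)$ with $R=0$. If $c$ is good, every $J$ in (12) with $|J|\le m$ lifts to the hypertree. Some $z_v$ then has weight one, so $\mathbb E\chi_J=0$. For good $c$, the bound in (11) thus improves to $2^{-m}$. Adding checks one at a time, and using that $m$ is arbitrary, we obtain
$$\log\Xi(\mathcal C)=o(|V|)\quad\text{uniformly in }\mathcal C\subseteq V.\tag{13}$$

The number of labellings satisfying $\mathcal C$ is $|A|^{|V|}2^{-|\mathcal C|}\Xi(\mathcal C)$. Summing over the sets $\mathcal C$ that omit at most $\delta|V|$ checks gives
$$h_\Sigma\le f+H_{\rm bin}(\delta)+\delta\log2.$$
Hence $h_\Sigma\le f$. Also, by (13), there are $\exp((f+o(1))|V|)$ exact solutions.

### 8.3 Most solutions model $\mu_0$

Fix $W$ and $m$ as above, and a good point $u$. Remove the checks inside $uW$, leaving
$$\mathcal C=V\setminus\{ug:gE\subseteq W\}.$$
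Let $N$ be the set of all checks meeting $uW$. It is connected and has size at most $k|W|$.

Let $\varphi$ be a function of $x|_{uW}$ with $|\varphi|\le1$ and $\mathbb E\varphi=0$. Expanding as before,
$$\mathbb E[\varphi\mid\mathcal C\text{ holds}]=\sum_J\mathbb E[\varphi\chi_J]\,\frac{\Xi(\mathcal C\setminus(N\cup J^+))}{\Xi(\mathcal C)},$$
where $J$ ranges over the subsets of $\mathcal C$ all of whose components meet $N$. With constants depending only on $W$ and $k$, the terms with $|J|=j$ satisfy three bounds:

- There are $O((3k^2)^j)$ of them, because $J\cup N$ is connected.
- The ratio is $O(4^j)$, by (11).
- We have $|\mathbb E[\varphi\chi_J]|\le\rho^{j-|W|}$, by integrating first over the sites outside $uW$.

The term $J=\varnothing$ vanishes because $\mathbb E\varphi=0$. The terms with $1\le|J|\le m$ vanish by $(*)$. Thus $\mathbb E[\varphi\mid\mathcal C\text{ holds}]=O(2^{-m})$.

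So, conditionally on $\mathcal C$, the law of $(x(ug))_{g\in W}$ is within $O(2^{-m})$ of uniform on $A^W$. Condition further on the checks inside $uW$, which have a fixed positive probability under the uniform law. For a uniformly random exact solution, the law of $(x(ug))_{g\in W}$ is then within $O(2^{-m})$ of the $W$-marginal of $\mu_0$.

Since $W$ and $m$ are arbitrary, the expected empirical measure of a uniformly random solution converges to $\mu_0$. Empirical measures are invariant, and $\mu_0$ is ergodic, hence extreme among invariant measures. It follows that the empirical measure converges to $\mu_0$ in probability.

For every $\mathcal O\ni\mu_0$, the set $\Omega_n(\mathcal O)$ therefore eventually contains at least half of the exact solutions. This gives $h_\Sigma\ge f$ and proves Theorem B with $h=f$. ∎
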